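# Every stochastic quadratic map is stochastically stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every quadratic map $x\mapsto x^2+v$, $v>-2$, that has an absolutely continuous invariant probability measure is strongly stochastically stable under centred additive noise. No growth, summability or recurrence condition is imposed on the critical orbit.

## 1. Introduction

Let $f(x)=x^2+v$ with $-2<v<0$, and let $\beta$ be its positive fixed point. Fix $\mathbb I=[-\beta',\beta']$ with $|v|<\beta'<\beta$. Then $f(\mathbb I)\subset\operatorname{int}\mathbb I$, so for small $\epsilon>0$ the recursion
$$X_{n+1}=f(X_n)+\epsilon\,\xi_{n+1}$$
defines a Markov chain on $\mathbb I$. We assume that the $\xi_n$ are independent and identically distributed in $[-1,1]$, have **mean zero**, and have a bounded density that is bounded below on some interval $[-a_0,a_0]$. Uniform noise is the standard example. We write *acip* for absolutely continuous invariant probability measure.

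**Theorem.** *Suppose that $f$ has an acip $\mu$. Then for all small $\epsilon$ the chain has a unique stationary measure $\mu_\epsilon$, and*
$$\Big\|\frac{d\mu_\epsilon}{dx}-\frac{d\mu}{dx}\Big\|_{L^1}\longrightarrow 0\qquad(\epsilon\to0).$$

A total variation limit of stationary measures is an acip. So the hypothesis is necessary: **the zero-noise limit exists in total variation if and only if $f$ has an acip.** The only other parameter with an acip is $v=-2$, where noisy orbits escape to infinity.

### Previous results

Stochastic stability was proposed by Kolmogorov and Sinai and is part of Palis's programme [P]. For unimodal maps it was proved by Katok and Kifer [KK] for Misiurewicz parameters, and by Benedicks and Young [BY] and Baladi and Viana [BV] under conditions of Benedicks–Carleson type. The criteria of [AA, AV] require hypotheses on the random orbits themselves.

The best previous result known to me is due to Shen [S2]. He proved strong stochastic stability under the summability condition
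$$\sum_n|Df^n(v)|^{-1}<\infty .$$
His theorem also covers multimodal maps and non-centred noise, which we do not treat. Summability is not necessary for an acip. The condition $|Df^n(v)|\to\infty$ suffices [BRSS], and even that is not necessary [Br].

The main obstacle beyond summability is intermittency. For a circle map with an acip and one neutral fixed point, Araújo and Tahzibi [AT] showed that zero-noise limits are convex combinations of the acip and a Dirac mass. Shen and van Strien [SvS] then excluded the Dirac mass. A quadratic map can be almost parabolic, or almost renormalizable, at infinitely many scales. All we know about these traps is that the unperturbed invariant measure is finite.

### Idea of the proof

We choose a radius $r=r(\epsilon)$ below which the noise overwhelms the critical orbit. Noisy orbits follow a deterministic orbit at a cost that we call its *action* (§3). The expected action accumulated before entering $(-r,r)$ is bounded by a constant times the probability of entering it (§5). So noise is invisible until a typical orbit comes $r$-close to $0$.

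Finiteness of $\mu$ shows, with no rate, that this takes much longer than any of the relevant traps can hold an orbit (§6). Finally, from any starting point the chain reaches a smooth macroscopic distribution on the shorter time scale, with probability bounded below (§7).

### Conventions

An acip excludes non-repelling cycles and infinite renormalizability. If $0$ is not recurrent, then $|Df^n(v)|$ grows exponentially and [S2] applies. **We assume from now on that $0$ is recurrent.** For standard facts on one-dimensional maps see [MS].

We write $x_n=f^n(x)$, $B(x,r)=(x-r,x+r)$, $B_r=B(0,r)$ and $\tau_r(x)=\min\{n\ge0:x_n\in B_r\}$. Deterministic orbits lie in $[-\beta,\beta]$. The constants $C,c>0$, and those implicit in $\asymp$, do not depend on $\epsilon$. "Vitali" refers to the fact that a cover of a set $F$ by open intervals has a finite disjoint subfamily of total length at least $|F|/4$.

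## 2. Preliminaries

### 2.1. Branches

The hyperbolic metric of $(a,b)$ has density $1/(x-a)+1/(b-x)$. Monotone branches of compositions of real quadratic polynomials have negative Schwarzian derivative, so they do not decrease hyperbolic length. Their inverses extend univalently to the slit plane, so Koebe's theorem applies.

A *lap* of $f^n$ is a maximal open interval of $\mathbb R$ without critical points of $f^n$. Let $D_n(x)$ be the $f^n$-image of the lap containing $x$. Let $1/\ell_n(x)$ be the hyperbolic density of $D_n(x)$ at $x_n$, and put
$$d_n(x)=\ell_n(x)/|Df^n(x)| .$$
Thus $d_0=\infty$, and we set $d_n=0$ at critical points of $f^n$. Define $d_n^\circ(x)$ in the same way, using the component of $D_n(x)\setminus\{0\}$ that contains $x_n$.

For $y>0$ let $S(y)$ be the least $m\ge1$ with $0\in f^m((0,y))$. It is finite and non-increasing in $y$.

Call $n$ a *cut* for $x$ if $0\in D_n(x)$. At a cut we write $y=|x_n|$, and $y^*\le\infty$ for the length of the component of $D_n(x)\setminus\{0\}$ containing $x_n$. The cut *creates* the endpoint $f^m(0)$ of $D_{n+m}(x)$ for $1\le m\le S(y)$. The segment from this endpoint to $x_{n+m}$ is $f^m[0,y]$. Every finite endpoint arises in this way.

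**Lemma 2.1.**

(a) *$d_n$ (for $n\ge1$) and $d_n^\circ$ are 1-Lipschitz. The map $f^n$ is univalent on the disc of radius $d_n(x)/4$ about $x$.*

(b) *$d_{n+1}\le d_n^\circ\le\min\{d_n,\ 2d_{n+1},\ |x_n|/|Df^n(x)|\}$, and $1/d_{n+1}\le 1/d_n+2|Df^n(x)|/|x_n|$.*

(c) *At a cut, $d_n^\circ-d_{n+1}=\frac12(1-y/y^*)\,d_n^\circ$. If also $n\ge1$, then $d_n/d_{n+1}\ge1+\ell_n/(2y)$.*

(d) *$\ell_{n+m}(x)\le\ell_m(x_n)$. If $2d_m(x_n)\le\ell_n(x)$, then $\ell_{n+m}(x)\ge\ell_m(x_n)/4$.*

*Proof.* Send the image interval to $(0,\infty)$ by a Möbius map, and let $h$ be the inverse branch. The function $q=|h'|^{-1/2}$ is positive and concave, so $0\le tq'/q\le1$. The derivative of $d=t|h'(t)|$ with respect to $x=h(t)$ is $\pm(1-2tq'/q)$. This gives the Lipschitz bound.

For (b) and (c), note that if $0\le a<x<b$, the hyperbolic density of $(a^2,b^2)$ pulls back under squaring to
$$\frac1{x-a}+\frac1{b-x}+\frac1{x+a}-\frac1{x+b}.$$
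The remaining assertions follow from the definitions and Koebe's theorem. ∎

### 2.2. Typical orbits

Blokh and Lyubich [BL] proved that $f$ is ergodic for Lebesgue measure and that $\mu$ has positive entropy. Hence $\chi=\int\log|Df|\,d\mu>0$. Lebesgue almost every orbit accumulates at $0$ and satisfies
$$\log|Df^n(x)|=\chi n+o(n),\qquad \log|x_n|=o(n).\tag{2.1}$$
By the mean ergodic theorem, the Cesàro averages of the images of any absolutely continuous probability measure converge to $\mu$ in total variation.

**Lemma 2.2.** *There is $\delta>0$ such that, for almost every $x$, the set $\{n:\ell_n(x)\ge4\delta\}$ contains a set of positive asymptotic density.*

*Proof.* In the natural extension of $\mu$, the sum $\Psi=\sum_{j\ge1}|x_{-j}|^{-1}|Df^j(x_{-j})|^{-1}$ is finite almost everywhere. By Lemma 2.1(b), $1/\ell_n(x_0)$ is at most twice the value of $\Psi$ at the $n$-th iterate. Birkhoff's theorem gives the claim for $\mu$-almost every point. Ergodicity and Lemma 2.1(d) extend it to Lebesgue almost every point. ∎

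### 2.3. The principal nest

A symmetric open interval is *nice* if the orbit of its boundary never enters it. Its pull-backs are nested or disjoint.

Let $I_0$ be the first interval of the principal nest of the last renormalization of $f$. Given the nice interval $I_k$, let $J_k\ni0$ be the central domain of the first return map to $I_k$. All other return domains are mapped diffeomorphically onto $I_k$. The central branch is
$$g_k=f^{p_k}|J_k=\Gamma_k\circ f,$$
where $\Gamma_k=f^{p_k-1}$ maps an interval $\tilde J_k\ni v$ diffeomorphically onto $I_k$. Let $q_k\ge1$ be least with $g_k^{q_k}(0)\notin J_k$. Let $I_{k+1}\ni 0$ be the pull-back of $J_k$ by $g_k^{q_k-1}$.

We use Lyubich's theorem on decay of geometry ([L1]; see also [L2, Theorem 2.1] and [S1]):
$$|J_k|/|I_k|\le Ce^{-ck}.\tag{2.2}$$

We have $g_k(0)\notin I_{k+1}$. Points of $J_k\setminus I_{k+1}$ satisfy $|g_k(x)|>|x|$ and move outward until they reach $I_k\setminus J_k$.

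For $x\in I_k\setminus I_{k+1}$, let $m$ be the first time its orbit lies in $J_k$ after having been in $I_k\setminus J_k$. Let $Q\subset Q^*$ be the pull-backs of $J_k\subset I_k$ by $f^m$ that contain $x$. We call $Q$ a *landing domain*. The map $f^m:Q^*\to I_k$ is a diffeomorphism. All points of $Q^*$ pass through the same return domains, and they avoid $I_{k+1}$ before time $m$.

Taking $x=g_k(0)$, put $A_{k+1}=g_k^{-1}(Q)$ and $\hat A_{k+1}=g_k^{-1}(Q^*)$. These are nice intervals. Contraction of hyperbolic length under pull-back gives
$$J_{k+1}\subset A_{k+1}\subset\hat A_{k+1}\subset I_{k+1},\qquad |A_{k+1}|/|\hat A_{k+1}|\le C(|J_k|/|I_k|)^{1/2}.\tag{2.3}$$
Each component of $\hat A_{k+1}\setminus A_{k+1}$ is mapped diffeomorphically onto a component of $I_k\setminus J_k$, in time at most $p_{k+1}$.

Let $t_k$ be the least time at which the image of a component of $I_k\setminus J_k$ contains $0$. The return domain containing $g_k^{q_k}(0)$ shows that $t_k\le p_{k+1}$. Hence
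$$t_{k+1}\le p_{k+1}+t_k\le2p_{k+1}.\tag{2.4}$$

## 3. Two lemmas on noise

Put
$$b_j(z)=\epsilon/|Df^j(z)|,\qquad e_n(z)^2=\sum_{j=0}^nb_j(z)^2,\qquad e_{-1}=0 .$$
Thus $e_n$ is the size of the accumulated noise, measured in the initial coordinate. Note that $b_j/d_j=\epsilon/\ell_j$. The following lemmas hold for a sufficiently small constant $\theta>0$, which we then fix. Let $\psi(t)=(1-t^2)_+^3$.

**Lemma 3.1 (tubes).** *Let $\rho_{n}\ge\dots\ge\rho_{m+1}>0$ with $\rho_j\le\theta d_j(u)$. Suppose the law of $X_n$ dominates $\kappa f^n_*(\mathrm{Leb}|B(u,\rho_n))$. Then the law of $X_m$, restricted to the event*
$$\mathcal T_u=\{X_j\in f^j(B(u,\rho_{j+1}))\text{ for }n\le j\le m\},$$
*dominates*
$$\kappa\exp\Big(-C\sum_{n<j\le m}\frac{b_j(u)^2}{\rho_j^2}\Big)\ f^m_*\Big(\psi\Big(\frac{\cdot-u}{\rho_{m+1}}\Big)\mathrm{Leb}\Big).$$

*Proof.* Let $\phi$ be the density of $f^j_*(\psi((\cdot-u)/\rho_j)\mathrm{Leb})$. Decreasing $\rho_j$ decreases this measure. So by induction it suffices to prove
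$$\mathbb E\,\phi(y-\epsilon\xi)\ge e^{-Cb_j^2/\rho_j^2}\phi(y).$$

Rescale so that the support of $\phi$ has length one and $\max\phi=1$. The noise then has size $a\asymp b_j/\rho_j$. By Koebe's theorem, $\phi$ is bounded in $C^2$, is comparable to the cube of the distance to the complement of its support, and is convex within a distance $c$ of either end.

Suppose $a\le c/2$. Within $c/2$ of an end, Jensen's inequality gives the claim with no loss. Elsewhere in the support, Taylor's formula and $\mathbb E\xi=0$ give a loss of at most $Ca^2\phi(y)$. This proves the claim for small $a$. If $a$ is bounded below, the lower bound on the noise density makes the left side at least $c'/a$ on the support, which suffices. ∎

**Lemma 3.2 (smoothing).** *Let $X_0=z+\epsilon\xi_0$, and suppose $e_{n-1}(z)\le\theta d_n(z)$. Put $\hat e=e_n(z)|Df^n(z)|$. Then $X_n$ has density at least $c/\hat e$ on $B(z_n,\theta\hat e)$.*

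*Proof.* The case $n=0$ is clear. Write $e=e_n$ and $d=d_n$, and first assume $e\le2\theta d$. We shift the noise along a one-parameter family, as in Bismut's approach to Malliavin calculus.

Let $h_j$ be the inverse branch of $f^j$ at $z$, and write $X_j=f^j(u_j)$, with $u_{-1}=z$. As long as $|u_{j-1}-z|\le d/10$, Koebe's theorem gives
$$u_j=h_j(f^j(u_{j-1})+\epsilon\xi_j)=u_{j-1}+ea_j\xi_j\big(1+O(|u_{j-1}-z|/d)\big)+O(b_j^2/d),\tag{3.1}$$
where $a_j=\epsilon/(e\,Df^j(z))$. Note that $\sum a_j^2=1$.

Realize $\xi_j$ so that $\xi_j=a_0U_j$ when $\iota_j=1$. Here $U_j$ is uniform on $[-1,1]$, and $\iota_j$ is an independent Bernoulli variable of mean $\pi_0>0$. For $|t|\le1/4$, replace every $U_j$ by $U_j+ta_j(1-U_j^2)$, and call the resulting orbit $u_j(t)$. It is non-decreasing in $t$ and in its starting point.

For fixed $t$, (3.1) is a martingale of total variance $O(e^2)$ plus a total drift $O(e)$. Consider the five starting points $z+id/40$, $|i|\le2$, and $t=\pm1/4$. By Doob's inequality, with probability $1-O(\theta^2)$ all these orbits move by less than $d/200$. By monotonicity the same then holds for every $t$.

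On this event, apply Koebe's theorem to the noisy compositions, with the two outer orbits supplying the space. It gives $\partial u_n/\partial u_j\asymp1$ along the middle orbit. Therefore
$$\partial_tu_n(t)\asymp e\,\mathcal V,\qquad \mathcal V=\sum a_j^2\iota_j(1-U_j^2).\tag{3.2}$$
Also, (3.1) and Chebyshev's inequality give $|u_n(0)-z-e\sum a_j\xi_j|\le\sqrt\theta\,e$ with probability $1-O(\theta)$.

For every $c_1>0$ there is $C_1$ such that the event
$$\mathcal V\ge\pi_0/2,\qquad \Big|\sum a_j\xi_j\Big|\le c_1,\qquad \Big|\sum a_jU_j\Big|\le C_1\tag{3.3}$$
has probability bounded below, uniformly in $(a_j)$. To see this, fix a small $\eta$.

- At the at most $\eta^{-2}$ indices with $|a_j|>\eta$, require $\iota_j=1$ and $|U_j|\le c_1\eta^2/2$.
- Over the other indices, $|\sum a_j\xi_j|\le c_1/2$ with probability at least $cc_1$. This follows from Chebyshev's inequality if the variance is small, and from the Berry–Esseen theorem otherwise.
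- By Chebyshev's inequality, the other two conditions then fail with probability $O(\eta^2+C_1^{-2})$, once $C_1$ is large.

Choose $c_1$ small, and then $\theta$ small. With probability at least $c$, (3.2) and (3.3) hold and $t\mapsto u_n(t)$ covers $B(z,c_2e)$, where $c_2$ is independent of $\theta$. On this event the Jacobian $\mathcal J_t=\prod(1-2ta_jU_j)$ of the substitution is at least $c$. So for $\varphi\ge0$,
$$\mathbb E\varphi(X_n)=2\int_{-1/4}^{1/4}\mathbb E[\varphi(X_n(t))\mathcal J_t]\,dt\ \ge\ \frac ce\int_{B(z,c_2e)}\varphi\circ f^n .$$
This proves the lemma when $e\le2\theta d$.

Otherwise $b_n>e_{n-1}$, so $\hat e\asymp\epsilon$. By the case already proved, applied at time $n-1$, we have $|f(X_{n-1})-z_n|\le a_0\epsilon/2$ with probability at least $c$. The last noise step then gives the conclusion. ∎

## 4. Deterministic geometry

### 4.1. Traps

Put $s_k=1/|D\Gamma_k(v)|$. We often drop the index $k$. Define $G(x)=\pm g(sx)/s$, where the sign is that of $D\Gamma$.

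If $|g(0)|\le|I|/4$, Koebe's theorem gives $s|I|\le C|J|^2$, so $s=o(|J|)$. Moreover, as $k\to\infty$,
$$G(x)=\gamma+x^2+o(1)\quad\text{in }C^2_{\rm loc},\qquad \gamma=G(0).$$
For $\gamma\in(-2,1/4)$ the map $x^2+\gamma$ sends a symmetric interval strictly into itself. Since the $g$-orbit of $0$ leaves $J$, one of the following holds:

- $\gamma\le-2+o(1)$, the *expanding type*;
- $\gamma\ge1/4-o(1)$, the *parabolic type*. In this case $|g|$ is increasing in $|x|$, and $|g(x)|>|x|$ on $J$.

In both cases $|g^j(0)|\ge|g(0)|\ge s/5$ for $1\le j\le q_k$.

Call $k$ a *$K_1$-trap* if $|g_k(0)|\le\min(K_1s_k,|I_k|/4)$. If $k<k'$ are $K_1$-traps, then $|J_{k'}|=o(s_k)$, because $|I_{k+1}|\le2|g_k(0)|$. So the scales of distinct traps are far apart.

Call $y>0$ *$K$-good* if no interval $P\subset[0,y]$ with $|P|\ge y/K$ is mapped into $B_{Ky}$ by a positive iterate of $f$. This is a form of the backward contraction property of [BRSS]. It fails only at traps.

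**Lemma 4.1.** *For every $K\ge3$ there is $K_1$ such that the following holds for small $y$. If $P\subset[0,y]$, $|P|\ge y/K$, $m\ge1$ and $f^m(P)\subset B_{Ky}$, then there is a $K_1$-trap $k$ such that $s_k/K_1\le y\le K_1s_k$ and $f^m|P$ is an iterate of $g_k$.*

*Proof.* It suffices to show that every sequence of such data with $y\to0$ has a subsequence on which the conclusion holds for some $K_1$.

Take the largest $k$ with $y\le|I_k|$. Pass to a subsequence, and replace $k$ by $k-1$ if $y\asymp|I_k|$. Then $c|I_{k+1}|\le y=o(|I_k|)$. Since $I=I_k$ is nice, $f^m|P$ is a composition of branches of the return map to $I$.

Suppose a non-central branch is used. Let $U$ be the domain of the first such branch, so that $g^j(P)\subset U$. Among the successive pull-backs of $U$ by $g$, only the $q_k$-th can contain $0$, and then it lies in $I_{k+1}$. So the pull-back containing $P$ either omits $0$ or lies in $I_{k+1}$. In both cases $P$ has hyperbolic length at least $c$ in it.

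One quadratic fold preserves such a lower bound, with a smaller constant. Hence, after the branch on $U$, the image of $P$ has hyperbolic length at least $c'$ in $I$. It cannot lie in $J\cup B_{Ky}$, which has hyperbolic length $o(1)$. So it lies in another non-central domain, and the same applies to all later returns. This contradicts $f^m(P)\subset B_{Ky}$.

Thus $f^m|P=g^i$, and $g^j(P)\subset J\cup B_{Ky}$ for $1\le j\le i$. Since $\operatorname{dist}(v,f(P))\le K^2|f(P)|$, Koebe's theorem gives $|g(0)|=o(|I|)$. Therefore $|g(0)|\ge s/5$.

Koebe's theorem also gives $|g^{j+1}(P)|\ge|g^j(P)|^2/(5s)$ for $j<i$. If $y/s\to\infty$, this forces $|g^i(P)|/y\to\infty$, which is false. So $y\le Cs$.

Finally, $B_{|g(0)|}$ contains no critical value of $g^i$. If $|g(0)|/y\to\infty$, then $P$ would have hyperbolic length $o(1)$ in a pull-back of this interval that omits $0$. This is impossible, so $|g(0)|\le Cy$. ∎

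**Lemma 4.2.**

(a) *If $R$ is $K$-good and $n=\tau_R(x)$, then $D_n(x)\supset B_{KR}$.*

(b) *Let $n$ be a cut for $x$. Suppose an endpoint of $D_n(x)$ was created at time $i$, and $|x_n|\le2|x_i|$. Then its distance from $x_n$ is at least $c|x_i|$.*

*Proof.* (a) The segment from $x_n$ to any finite endpoint contains an iterate of $[0,R]$. So it is not contained in $B_{KR}$.

(b) Put $y=|x_i|$ and $m=n-i$. If $y$ is bounded below, then $m$ is bounded and the claim is clear. Otherwise we may assume $f^m[0,y]\subset B_{3y}$. By Lemma 4.1, $f^m=g^j$ on $[0,y]$ for a trap with $s\asymp y$.

In the parabolic type, the endpoint $g^j(0)$ lies between $0$ and $x_n$, so $n$ is not a cut. In the expanding type, every $g$-iterate of $[0,y]$ has an endpoint outside $B_{1.9s}$, and $g$ expands the part outside $B_s$. So the length stays at least $\min(|g[0,y]|,0.9s)\ge cy$. ∎

### 4.2. Escape to large scale

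Given $r$, say that $u$ *escapes at scale $w$* if there is $m\le\tau_r(u)$ with $\ell_m(u)\ge4\delta$ and $d_m(u)\le w$.

**Lemma 4.3.** *After decreasing $\delta$, there is $C_0\ge20$ such that the following hold as $r\to0$.*

(a) *A fraction at least $c$ of $B(v,9r^2)$ escapes at scale $C_0r^2$.*

(b) *If $I_{k+1}\subset B_r\subset J_k$, and $W\subset B_{Cr}\setminus B_r$ is an interval of length $\asymp r$, then a fraction at least $c$ of $W$ escapes at scale $o(r)$.*

*Proof.* Fix a small $\eta>0$ and then a large $k_0$. For $k>k_0$, call $x\in I_k$ *$k$-free* if there is $m\ge1$ such that
$$x_m\in J_{k_0},\qquad D_m(x)\supset I_{k_0},\qquad x_j\notin A_k\ \text{ for }0<j<m .$$
Then $\ell_m(x)\ge4\delta$ if $\delta$ is small, and $|Df^m(x)|\ge4\delta/|x|$ by Lemma 2.1(b). The pull-back of $I_{k_0}$ at $x$ omits $0$, so it lies in $I_k$. Hence the covering of $I_{k_0}$ persists if we precede $f^m$ by any diffeomorphic branch onto $I_k$.

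*Step 1: all but a fraction $\eta/2$ of $\hat A_k$ is $k$-free.* By §2.3, $\hat A_k\setminus A_k$ is partitioned, up to measure zero, into intervals that are mapped diffeomorphically onto $I_{k-1}$ without returning to $I_k$ on the way. Follow these by the first entry map to $\hat A_{k-1}$. Discard the points that land in $A_{k-1}$, and repeat. On reaching $I_{k_0}$, wait for the first entry to $J_{k_0}$.

Pull-backs contract hyperbolic length, so the discarded fraction is at most $C\sum_{j>k_0}|A_j|/|\hat A_j|$. By (2.2) and (2.3), this is less than $\eta/2$ for large $k_0$.

*Step 2: if $J_k\subset B_R\subset A_k$, a fraction $c$ of $[R,3R]$ is $k$-free.* For almost every $x\in[1.9R,2.1R]$, consider the first positive time at which its orbit enters $\eta\hat A_k$. Only non-central returns to $I_k$ are used, so $I_k$ pulls back diffeomorphically.

Each pull-back of $\eta\hat A_k$ along this orbit therefore has length at most $C\eta$ times its distance from $0$. The intermediate ones avoid $A_k$, and the last lies in $[R,3R]$. Step 1, bounded distortion and Vitali give the claim.

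Applying $f$ to $[r,3r]$ proves (a) when $J_k\subset B_r\subset A_k$. It remains to treat $A_{k+1}\subset B_r\subset J_k$.

*Step 3: the case $I_{k+1}\subset B_r$.* For a landing domain $Q$, let $Q'\subset Q^*$ be the pull-back of $3J_k$. By Step 2, a fraction $c$ of $Q'$ is mapped to $k$-free points outside $J_k$. If $Q'$ is disjoint from $B_r$, these points escape at scale $C|Q|$.

Since $0\notin Q^*$, every landing domain meeting $B_{Cr}$ has length $o(r)$. Vitali gives (b). Applying $f$ to $[r,2r]$ gives (a) in this case.

*Step 4: the case $A_{k+1}\subset B_r\subset I_{k+1}$.* Consider the family of $\Gamma_k$-preimages of all the pairs $(Q,Q^*)$ and of the pair $(I_{k+1},I_k)$. Of any two pairs, one has its outer interval disjoint from the other's inner interval. Each inner interval has length $o(1)$ times its distance to the boundary of its outer interval. So all inner intervals meeting $B(v,2r^2)$ have length $o(r^2)$, with at most one exception $Q_0$.

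There is an interval $W\subset B(v,2r^2)\cap\tilde J_k$ of length $r^2/3$ that is disjoint from $Q_0$:

- If $|Q_0|<r^2/3$, find it inside $[v,v+r^2]$.
- Otherwise $B(v,2r^2)\subset\tilde J_k$. If $v\notin Q_0$, use the other side of $v$.
- If $v\in Q_0$, then $Q_0\cap[v,\infty)=f(A_{k+1})\subset[v,v+r^2)$, so use $[v+r^2,v+2r^2]$.

The argument of Step 3, applied in $W$, proves (a). ∎

## 5. The action

We call $\sum_j\epsilon^2/\ell_j^2$ the *action* of an orbit segment. By Lemma 3.1 it bounds the cost for noisy orbits to follow the segment.

Let $\mathcal M(y)$ be the set of $m\ge1$ such that, for some $y'>y$, the map $f^m$ is monotone on $[0,y']$ and $|f^m[y,y']|\ge|f^m[0,y]|$. Put
$$\alpha(y)=\epsilon^2\sum_{m\in\mathcal M(y)}|f^m[0,y]|^{-2}.$$
This is finite and non-increasing in $y$.

Let $m\in\mathcal M(y)$ and $y\ge2r$. Apply cross-ratio expansion by $f^{m-1}$ to the points $f(0),f(r),f(y),f(y')$, and use $|f^m[0,y']|\le2|f^m[y,y']|$. We obtain
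$$|f^m[0,y]|\ge\frac3{16}\,\frac{(y/r)^2}{1-y/y'}\,|f^m[0,r]|.\tag{5.1}$$
In particular,
$$\alpha(y)\le C(r/y)^4\alpha(r).\tag{5.2}$$

**Proposition 5.1.** *Let $r>0$ be small and $\tau=\tau_r$.*

(a) *For every $t$,*
$$\int_{\{\tau>t\}}\ \sum_{j\le t}\frac{\epsilon^2}{\ell_j^2}\le C\alpha(r)\,|\{\tau\le t\}| .$$

(b) *For every interval $W$ and every $\Lambda\ge1$,*
$$\int_W\ \sum_{j\le\tau,\ d_j\le\Lambda|W|}\frac{\epsilon^2}{\ell_j^2}\le C\Lambda\,\alpha(r)\,|W| .$$

*Proof.* In (a) take $W=[-\beta,\beta]$. Let $W_i=\{u\in W:\tau(u)>i\}$. For $u\in W_i$, put $\kappa_i(u)=(r/y)^4(1-y/y^*)^2$ if $i$ is a cut, and $\kappa_i(u)=0$ otherwise.

Charge each term $\epsilon^2/\ell_j^2$ to the cut $i$ that created the endpoint of $D_j(u)$ nearest to $u_j$. Then $j-i\in\mathcal M(y)$, with $y'\le y^*$. So the total charge to $i$ is at most $4\alpha(r)$.

The charge is also at most $C\alpha(r)\kappa_i(u)$. For $y\ge2r$ this is (5.1). For $r\le y<2r$, Lemma 4.2(b) gives $1-y/y^*\ge c$, so $\kappa_i\ge c$.

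We bound $\sum_i\int\kappa_i$ by telescoping the boundary sums
$$\Pi_i^\circ=\sum_{a\in\partial W_i}d_i^\circ(a),\qquad \Pi_i=\sum_{a\in\partial W_i}d_{i+1}(a).$$

Consider a component of $W_i$ on which $i$ is a cut. Let $a$ be its endpoint whose $f^i$-image is nearer to $0$, and put $y_a=|a_i|\ge r$. Let $\phi$ be the absolute derivative of the inverse branch on $(0,y^*)$. Since $\phi^{-1/2}$ is concave, $\phi(y)(1-y/y^*)^2$ is non-increasing. So the integral of $\kappa_i$ over the component is at most
$$\tfrac13\,y_a\,\phi(y_a)(1-y_a/y^*)^2=\tfrac13(1-y_a/y^*)\,d_i^\circ(a)\le d_i^\circ(a)-d_{i+1}(a),$$
by Lemma 2.1(c). Hence
$$\int_{W_i}\kappa_i\le\Pi_i^\circ-\Pi_i .$$

Passing from $W_{i-1}$ to $W_i$ removes at most one interval from each component. Every new endpoint is joined, through removed points, either to a removed old endpoint or to a zero of $f^i$, where $d_i^\circ=0$. Since $d_i^\circ$ is 1-Lipschitz and $d_i^\circ\le d_i$,
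$$\Pi_i^\circ\le\Pi_{i-1}+|W_{i-1}\setminus W_i| .$$

In (a), the points $\pm\beta$ are never removed and never play the role of $a$. So they can be omitted from the boundary sums. Telescoping gives $\sum_{i\le t}\int\kappa_i\le|\{\tau\le t\}|$, which proves (a).

In (b), let $n$ be least with $\min_Wd_{n+1}\le\Lambda|W|$. Then $f^n$ is monotone on $W$, so $W_n$ has at most two components. By Lemma 2.1, $\Pi_n^\circ\le C\Lambda|W|$. Telescoping gives $\sum_{i\ge n}\int\kappa_i\le C\Lambda|W|$. Only times $j>n$ occur in the sum. So at most two cuts before $n$ are charged, namely those that created the endpoints of $D_n(u)$. Each costs at most $4\alpha(r)$. ∎

### Noise along the critical orbit

Fix $K_0=2C_0\theta^{-3}$. Let $n(y)$ be the largest $n\ge 0$ with $d_n(v)\ge K_0y^2$, and put
$$\lambda(y)=e_{n(y)}(v)/y^2 .$$
This is non-increasing in $y$. For $j\le n(y)$ the map $f^j$ is almost affine on $B(v,10y^2)$. Therefore
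$$\lambda(y)^2\le C\alpha(y).\tag{5.3}$$

**Lemma 5.2.** *There is $K$ with the following property. If $y$ is small and $K$-good, and $P\subset[0,y]$ is an interval with $|P|\ge y/2$, then*
$$\epsilon^2\sum_{m\ge1:\ f^m|P\text{ monotone}}|f^m(P)|^{-2}\le C\lambda(2y)^2 .$$
*In particular, $\alpha(y)\asymp\lambda(y)^2\asymp\lambda(2y)^2$.*

*Proof.* Put $W=f(P)$, and let $j^*$ be the last $j$ for which $f^j|W$ is monotone. The terms $\epsilon^2|f^j(W)|^{-2}$ with $j\le n(2y)$ add up to at most $C\lambda(2y)^2$.

For $n(2y)<j\le j^*$ we have $d_j\le C|W|$ on $W$. So $f^j(W)$ has hyperbolic length at least $c$ in $D_j$. Hence $|f^j(W)|\ge c\,\ell_j(u)$ for every $u\in W$.

For $j<j^*$, the interior of $f^j(W)$ omits $0$. So the points of $W$ with $\tau_{Ky}<j^*$ form at most two end intervals, each mapped into $B_{Ky}$ by a single iterate. By goodness they cover at most half of $W$, provided $K\ge32$.

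Integrate over the other points and apply Proposition 5.1(b) with $r=Ky$. By (5.2), the whole sum is at most
$$C\lambda(2y)^2+C\alpha(Ky)\le C\lambda(2y)^2+CK^{-4}\alpha(y),$$
with $C$ independent of $K$. For $P=[0,y]$ the sum is at least $\alpha(y)$. So $\alpha(y)\le C\lambda(2y)^2$ when $K$ is large, and the general case follows. ∎

Fix this $K$ and a corresponding $K_1\ge5$. From now on "trap" means $K_1$-trap. The relative noise in one period of a trap is
$$\sigma=e_{p-1}(v)/s^2 .$$

Fix a large $L\ge K_1$. For a parabolic trap, let $i(y)$ be the least $i\ge1$ with $|g^i(y)|\ge Ls$, and put $N=i(0)$. For an expanding trap, put $N=1$.

In a parabolic trap, $G(x)-x\asymp\Delta+(x-x_*)^2$ on bounded sets, where $\Delta>0$ is the minimum and is attained at $x_*$. We use the standard estimates for an almost parabolic passage (Yoccoz's lemma; see [FM]). They state that $N\asymp\Delta^{-1/2}$ and that, for $x\asymp1$ and $j\le i=i(sx)$,
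$$G(x)-x\asymp\min(i,N+1-i)^{-2},\qquad DG^j(x)\asymp\frac{G^{j+1}(x)-G^j(x)}{G(x)-x}.\tag{5.4}$$
Moreover, $x-x_*\asymp1/i$ if $i=o(N)$.

Each period adds noise of size $s\sigma$. Adding variances with the amplification factors (5.4) gives
$$e_n(z)|Df^n(z)|\asymp s\,\sigma\,i(y)^{5/2}\qquad\text{for } y\asymp s,\ z=f(y),\ n=i(y)p-1 .\tag{5.5}$$

**Lemma 5.3.** *If $L$ is large enough, then for every sufficiently deep trap and $s/(2K_1)\le y\le2Ls$,*
$$c\,\sigma\le\lambda(y)\le C\sigma N^{5/2}.$$

*Proof.* Since $d_{p-1}(v)\ge cs|I|\gg s^2$, we have $n(y)\ge p-1$. This gives the lower bound.

By Lemma 2.1(b),
$$d_{ip}(v)\le s^2|G^i(0)|/|DG^{i-1}(\gamma)| .$$
When $|G^i(0)|$ first exceeds $K_1$, the right side is at most $Cs^2$. This follows from (5.4) in the parabolic type, and from expansion in the other type. Each further step multiplies the right side by at most $3/4$.

So for large $L$ we have $n(y)<i^*p$, where $i^*$ is least with $|G^{i^*}(0)|\ge L$. Hence
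$$\lambda(y)^2\le C\sigma^2\sum_{i<i^*}|DG^i(\gamma)|^{-2}\le C\sigma^2N^5 .\qquad∎$$

Call $[s/K_1,Ls]$ the *window* of the trap. Call $y$ *regular* if it is smaller than a fixed small constant and lies in no window. Regular scales are $K$-good by Lemma 4.1.

## 6. Time scales

Put
$$\Sigma(r_0)=\sum_{j\ge0,\ 2^jr_0\le\beta}S(2^jr_0).$$
The next proposition is where the finiteness of $\mu$ controls the traps.

**Proposition 6.1.** *Let $r\to0$ along a sequence, and let $cr\le r_0\le r$. There are times $T$ such that:*

(a) *$|\{\tau_r\le\Lambda T\}|\to0$ for every fixed $\Lambda$;*

(b) *the set $E=\{u:\ell_m(u)\ge4\delta\text{ and }d_m(u)\le r^2\text{ for some }m\le T\}$ satisfies $\sup_{r\le R\le\beta}|B_R\setminus E|/R\to0$;*

(c) *$\Sigma(r_0)\le T$.*

*Proof.* Call a sequence of times *short* if it satisfies (a). The maximum of two short sequences is short, and $E=E_T$ increases with $T$. So we may treat (b) and (c) separately.

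Fix $\Lambda>1$, and let $t$ be least with $|\{\tau_r\le t\}|\ge1/\Lambda$. By (2.1), $t/\log(1/r)\to\infty$. By (2.1) and Lemma 2.2, almost every $x$ has the following property once $t$ is large. For each $n\le t$ there is $m\in[t/2\Lambda,t/\Lambda]$ with
$$\ell_m(x_n)\ge\ell_{n+m}(x)\ge4\delta,\qquad |Df^m(x_n)|\ge e^{\chi t/4\Lambda}.$$
Thus the set $Y$ of points $x$ with $x_n\notin E_{t/\Lambda}$ for some $n\le t$ has measure $o(1)$.

Let $R\ge r$ be 3-good. By Lemma 4.2(a), each point with $\tau_R\le t$ lies in a pull-back of $B_R$ of bounded distortion. Vitali gives
$$|Y|\ge c\Lambda^{-1}|B_R\setminus E_{t/\Lambda}|/R .$$
By Lemma 4.1, every small $R$ is comparable to a larger 3-good scale. For $R$ bounded below, use $n=0$. So (b) holds with $T=t/\Lambda$. Letting $\Lambda\to\infty$ slowly gives a short $T$ satisfying (b).

By (b), $E$ meets $[r_0/3,r_0/2]$. So $f^m((0,r_0))$ contains an interval of length $\delta$ for some $m\le T$. Hence $S(r_0)\le T+C$, and $S(r_0)$ is short.

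It remains to show that $\Sigma=\Sigma(r_0)$ is short. Let $K'$ be a large power of $2$, and let $R=2^jr_0\ge r$ be small and $K'$-good. By Lemma 4.2(a) and Koebe's theorem, for any $t$,
$$|\{\tau_r\le t\}|\le\sum_h|h(B_R)|\le\frac C{K'}\sum_h\big|h[K'R/4,K'R/2]\big| .$$
Here $h$ runs over the inverse branches of $f^n$, $n\le t$, defined on $B_{K'R}$. The last sum is at most the integral of the number of cuts $n\le t$ with $x_n\in[K'R/4,K'R/2]$.

Such a cut creates an endpoint that survives for at least $S(K'R/2)$ and at most $S(r_0)$ steps. An interval has only two endpoints. Multiplying by $S(K'R/2)$ and summing over $R$, we get
$$K'\,\Sigma'\,|\{\tau_r\le t\}|\le C(t+S(r_0)),\qquad \Sigma'=\sum_RS(K'R/2).$$

The small scales that are not $K'$-good lie in widely separated ranges of bounded ratio. Since $S$ is monotone, $\Sigma\le2\Sigma'+C(K')S(r_0)$. So either $\Sigma\le2C(K')S(r_0)$, or $|\{\tau_r\le\Lambda\Sigma\}|\le C\Lambda/K'$. As $K'$ is arbitrary, $\Sigma$ is short. ∎

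Next we show that $\Sigma$ bounds the relevant waiting times for *every* orbit.

**Proposition 6.2.** *Suppose $\tau_{r_0}(z)\ge n$, and write $\Sigma=\Sigma(r_0)$.*

(a) *If $n>\Sigma$, there is $j\in[n-\Sigma,n)$ with $\ell_j(z)\ge c|z_j|$.*

(b) *If $r_0$ is regular, $\alpha(r_0)\ge1$ and $e_{n-1}(z)\le d_n(z)$, then $n\le C\Sigma$.*

*Proof.* Go back from time $n$ to the cut that created the nearest endpoint of $D_n(z)$, and repeat. This gives times $0=n_0<\dots<n_{\bar l}=n$. For $l<\bar l$ put $y_l=|z_{n_l}|\ge r_0$. Then $n_{l+1}-n_l\le S(y_l)$. By Lemma 4.2(b),
$$y_{l+1}>2y_l\qquad\text{or}\qquad \ell_{n_{l+1}}\ge cy_l\ge cy_{l+1}/2 .\tag{6.1}$$
A run of steps along which $y_l$ keeps doubling lasts at most $\Sigma$. This proves (a).

For (b), put $\varrho_l=e_{n_l}(z)/d_{n_l+1}(z)\le1$. By Lemma 2.1(c),
$$\varrho_{l+1}\ge\varrho_l\big(1+\ell_{n_{l+1}}/(2y_{l+1})\big).$$
With (6.1), this shows that for a small fixed $\eta>0$,
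$$\varrho_{l+1}\,y_{l+1}^\eta\ge(1+c)\,\varrho_l\,y_l^\eta .\tag{6.2}$$

*A lower bound on $\varrho$.* Write $y=y_l$, and assume $l+2<\bar l$. For $1\le m\le n(y)+1$, the point $f^m(0)$ is strictly the nearest endpoint of $D_m(y)$. So the nearest endpoint of $D_{n_l+m}(z)$ was not created after $n_l$. It follows that $n_{l+2}>n_l+n(y)+1$.

The ratio $e_j/d_j$ is non-decreasing in $j$. Evaluating it at $j=n_l+n(y)+1$ gives
$$\varrho_{l+2}\ge c\lambda(y).\tag{6.3}$$
If $y$ lies in a parabolic window, $f^m(0)$ is strictly the nearest endpoint for all $m\le i(y)p$. Indeed, the other side of $D_{jp}(y)$ extends to $\partial I$ for each $1\le j\le i(y)$. The same argument and (5.5) then give
$$\varrho_{l+2}\ge c\,\sigma\,i(y)^{5/2}.\tag{6.4}$$

*Counting.* Define a list of *marks*, counted with multiplicity. It contains all the scales $2^jr_0\le\beta$. For each parabolic window above $r_0$ with $N\ge6$, and each $1\le h\le\log_2N$, it also contains the least $R$ with $i(R)\le2^{-h}N$. Let $\nu(y)$ be the number of marks that are at most $y$.

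We have $\lambda(r_0)\ge c$. Doubling a regular scale changes $\lambda$ by a bounded factor (Lemma 5.2). Crossing a window changes it by a factor at most $CN^{5/2}$ (Lemma 5.3). At scales bounded below, $\lambda\asymp\epsilon$. So (6.3) and (6.4) give
$$\varrho_{l+2}\ge e^{-C\nu(y_l)} .$$

Also $r_0\le y_l\le2^{\nu(y_l)}r_0$. By (6.2), any two indices $l$ with $\nu(y_l)\le j$ differ by at most $Cj$. Since $S$ is non-increasing, summation by parts gives
$$n\le\sum_lS(y_l)\le C\sum_{\text{marks }R}S(R).$$

It remains to bound the contribution of the extra marks. Fix a parabolic window, and let $j_0$ be the number of $g$-iterates that $Ls$ needs to leave $J$. As long as $g(x)\in J$ we have $|g(x)|\ge x^2/(2s)$. Hence $2^{j_0}\le C\log(|J|/s)$.

An extra mark $R$ satisfies $R\ge|g^2(0)|$. So one period after $R$ leaves $J$, the image of $[0,R]$ contains a component of $I\setminus J$. By (2.4), $S(R)\le p\,(i(R)+j_0+3)$. The extra marks of this window therefore contribute at most
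$$Cp\,(N+j_0\log N)\le CpN+Cp\log(|J|/s).$$

The term $pN$ is at most the value of $S$ at the last scale $2^jr_0$ below the window. The term $p\log(|J|/s)$ is at most $C$ times the part of $\Sigma$ coming from $[s,|J|/2]$, where $S\ge p$. These ranges are disjoint for distinct traps. So the total is at most $C\Sigma$. ∎

## 7. Proof of the theorem

Take any sequence $\epsilon\to0$. We pass to subsequences freely, and constants may depend on the subsequence.

### 7.1. The cut-off radius

Fix a large $M$. Let $r_0$ be the largest regular dyadic scale with $\alpha(r_0)\ge M$. It exists because $\alpha(y)\ge\epsilon^2y^{-4}$, and $r_0\to0$. Let $r_1$ be the next larger regular dyadic scale, so that $\alpha(r_1)<M$. There are two cases.

**Case G: $\alpha(r_0)$ is bounded.** Put $r=r_0$ and $V=B_{2r}$.

**Case P: $\alpha(r_0)\to\infty$.** By (5.3) and Lemmas 5.2 and 5.3, a parabolic window lies between $r_0$ and $r_1$, and its trap satisfies
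$$\sigma\le C,\qquad \sigma N^{5/2}\to\infty .$$
Put $i_0=\lceil\sigma^{-2/5}\rceil=o(N)$. Choose $r\in(0,Ls)$ in the backward $g$-orbit of $\partial J$ with $i(r)=i_0$, and put $V=B_r$. Then $r_0\le r\asymp s\asymp r_0$ and $I_{k+1}\subset B_r\subset J_k$.

In both cases
$$\alpha(r)\le C.\tag{7.1}$$
To check this in Case P, note that $|g^j[0,r]|\ge cs/i_0^2$ for $j\le i_0$, by (5.4). So the first $i_0+1$ periods contribute at most $C\sigma^2i_0^5\le C$. After that, the image of $[0,r]$ contains $[r_1/2,r_1]$, up to sign. By Lemma 5.2 the remaining terms add up to at most $C\lambda(2r_1)^2\le C$.

Take $T$ from Proposition 6.1, and write $\tau=\tau_r$. Choose integers $H$ with
$$H/T\to\infty,\qquad |\{\tau\le H\}|\to0 .$$

### 7.2. Smooth initial distributions

Let $Z\subset\mathbb I$ be any Borel set, depending on $\epsilon$. Put
$$\Phi(x)=\frac1H\sum_{n<H}\mathbb P_x(X_n\in Z).$$
We claim that for every fixed interval $B\subset\mathbb I$,
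$$\frac1{|B|}\int_B\Phi=\mu(Z)+o(1).\tag{7.2}$$

Start the chain with normalized Lebesgue measure $m_B$ on $B$. For $u\in B$, apply Lemma 3.1 with $\rho_j=\min(\theta d_j(u),\operatorname{dist}(u,\partial B))$. The sum in the exponent is at most
$$\mathcal A(u)=\theta^{-2}\sum_{j\le H}\frac{\epsilon^2}{\ell_j(u)^2}+\frac{\epsilon^2\sum_{j\ge0}|Df^j(u)|^{-2}}{\operatorname{dist}(u,\partial B)^2}.$$
This tends to $0$ in measure, by Proposition 5.1(a), (7.1) and (2.1).

Distinct $f^n$-preimages of a point have distinct sign sequences, so their tube events are disjoint. Evaluate the density bound of Lemma 3.1 at the centre of each tube, and sum over preimages. This shows that for $n<H$ the law of $X_n$ dominates $f^n_*(e^{-C\mathcal A}m_B)$. It therefore differs from $f^n_*m_B$ by $o(1)$ in total variation, uniformly in $n<H$. Now (7.2) follows from §2.2.

We shall prove that
$$\sup_{\mathbb I}\Phi\le\mu(Z)+o(1).\tag{7.3}$$
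Suppose instead that $\sup\Phi-\mu(Z)\ge c$ along a subsequence, and put $\omega=\sup\Phi-\Phi\ge0$. Then $\inf\omega=0$, and $\omega$ has two further properties.

- **(i)** The mean of $\omega$ is bounded below on subintervals of $\mathbb I$ whose length is bounded below. This follows from (7.2).
- **(ii)** $\omega(x)=\mathbb E_x\omega(X_\zeta)+o(1)$ for every stopping time $\zeta\le CT$. This is optional stopping, since $|\mathbb E_x\Phi(X_1)-\Phi(x)|\le1/H$.

We will show that $\omega\ge c$ everywhere, which is a contradiction.

### 7.3. Transfer from a cell

Let $x\in\mathbb I$ and $z=f(x)$. Start the chain from $x$ at time $-1$, so that $X_0=z+\epsilon\xi_0$. Call $W=B(z,w)$ a *cell of order $n$* if $n\le CT$ and
$$w\le\theta^3\min(d_n(z),e_n(z)),\qquad \max(d_{n+1}(z),e_n(z))\le Cw .$$

**Lemma 7.1.** *Let $W$ be a cell of order $n$, and let $F\subset W$ with $|F|\ge cw$. Then $\omega(x)\ge c'>0$ in each of the following situations.*

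(a) *Each $u\in F$ has a time $j\in(n,\tau(u)]$ with $\ell_j(u)\ge\delta$.*

(b) *$\tau\ge n$ on $F$, and $\inf_{B_r}\omega\ge c$.*

*Proof.* For $u\in F$, let $m(u)$ be the least $m\ge n$ such that $\ell_{m+1}(u)\ge\delta$ or $u_m\in B_r$. Then $m(u)\le\tau(u)$. In situation (a), the first alternative holds at $m(u)$.

*The time $m(u)$ is mostly $O(T)$.* Call $u$ slow if $m(u)>n+3T$. For such $u$, Proposition 6.2(a) gives $j\in(n,n+T]$ with $\ell_j(u)\ge c|u_j|\ge cr$. So $u$ has a neighbourhood $Q$, of length at most $d_j(u)\le Cw$, that $f^j$ maps with bounded distortion onto $B(u_j,c'|u_j|)$.

By Proposition 6.1(b), all but a fraction $o(1)$ of $Q$ is mapped into $E$. By Lemma 2.1(d), those points are not slow. Cover compact subsets of the slow set by such intervals with multiplicity at most two. This shows that the slow set has measure $o(w)$.

*The cost is mostly bounded.* Let $n_0\le n$ be least with $e_{n_0}(z)\ge\theta^{-2}w$. By Lemma 3.2, the law of $X_{n_0}$ dominates $(c/w)f^{n_0}_*(\mathrm{Leb}|B(z,2w))$. Put $\rho_j(u)=\theta\min(w,d_j(u))$. Then
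$$\sum_{j\le m(u)}\frac{b_j(u)^2}{\rho_j(u)^2}\le C+C\sum_{n<j\le m(u)}\frac{\epsilon^2}{\ell_j(u)^2}.$$
By Proposition 5.1(b), (7.1) and Markov's inequality, this is bounded on a set $F'\subset F$ of non-slow points with $|F'|\ge cw$.

*Disjoint tubes.* For $u\in F'$, let $\mathcal T_u$ be the tube event of Lemma 3.1 from time $n_0$ to time $m(u)$, and put $\bar\rho(u)=\rho_{m(u)+1}(u)$.

Suppose $\mathcal T_u$ meets $\mathcal T_{u'}$, with $m=m(u)\le m(u')$. Then $u_j$ and $u'_j$ have the same sign for all $j\le m$, so $u$ and $u'$ lie in one lap of $f^{m+1}$. Hence $B(u,\rho_{m+1}(u))$ meets $B(u',\rho_{m+1}(u'))$. Since $\rho_{m+1}$ is $\theta$-Lipschitz, $|u-u'|<3\bar\rho(u)$.

By Vitali we can therefore choose finitely many $u\in F'$ with disjoint events $\mathcal T_u$ and $\sum\bar\rho(u)\ge cw$. Stop the chain at time $m(u)$ on $\mathcal T_u$, and at time $n+3T$ otherwise. By (ii) and Lemma 3.1,
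$$\omega(x)\ge\frac cw\sum_u\int_{B(u,\bar\rho(u)/2)}\omega\circ f^{m(u)}\ -\ o(1).$$

If $\ell_{m(u)+1}(u)\ge\delta$, the image of the interval of integration has length at least $c$, and (i) applies. Otherwise we are in situation (b), and one half of the interval is mapped into $B_r$. In either case the integral is at least $c\bar\rho(u)$. ∎

### 7.4. Starting near the critical point

We prove that
$$\inf_V\omega\ge c.\tag{7.4}$$

**Case G.** Let $x\in V$, so that $|z-v|\le4r^2$. Take $w=C_0r^2$ and $n=n(r)<S(r)$. By Lemma 5.2, $e_n(z)\asymp r^2\lambda(r)\asymp r^2\sqrt{\alpha(r)}$. By the choice of $K_0$, the interval $W=B(z,w)$ is a cell of order $n$, provided $M$ was chosen large enough.

This cell contains $B(v,9r^2)$. By Lemma 4.3(a), a fraction $c$ of it escapes at scale $w$. The escape times exceed $n$, because $d_n>w$ on $W$. Lemma 7.1(a) gives (7.4).

**Case P.** Call $x$ an *exit point* if $r\le|x|\le Cs$ and $i(x)\asymp i_0$.

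For an exit point take $n=i(x)p-1$. We have $|z_n|\asymp s$ and $\ell_n(z)\ge cs$. By (5.5), $e_n(z)|Df^n(z)|\asymp s$. So $w=\theta^3\min(d_n,e_n)$ defines a cell of order $n$.

Since $|g|$ is increasing, the right half of this cell avoids $B_r$ up to time $n$. Its $f^n$-image is an interval as in Lemma 4.3(b). That lemma, Lemma 2.1(d) and Lemma 7.1(a) give $\omega\ge c$ at exit points.

Now $pN\le S(r_0)\le T$. By (ii), it remains to show that from any $x\in B_r$ the chain reaches an exit point within $CN$ periods, with probability at least $c$. For this argument take $X_0=x$.

*Suppose $\sigma\ge c$.* Then $i_0$ is bounded. By Lemma 3.2, with probability at least $c$ we have $|x|+cs\le|X_p|\le Cs$. Boundedly many periods therefore suffice.

*Suppose $\sigma\to0$.* Put $Y_i=\pm X_{ip}/s$, with the sign used to define $G$, and
$$\eta=\max(\Delta^{1/2},\sigma^{2/3})=o(1/i_0).$$
During the $i$-th period, follow the predicted position $\pm f^{p-j}(X_{ip+j})/s$ for $0\le j\le p$. It starts at $G(Y_i)$ and ends at $Y_{i+1}$.

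As long as the predicted position stays bounded, Koebe's theorem shows that its $j$-th increment is $a_j\xi(1+o(1))+O(a_j^2)$. Here the $a_j$ are deterministic with $\sum_ja_j^2=\sigma^2$, and the factor $1+o(1)$ depends only on the past. Let $\Xi(t)$ be the sum of these increments up to time $t$, measured in periods.

Fix a large $\Lambda$. For $t\le\Lambda/\eta$, Doob's inequality shows that $\Xi$ differs from the corresponding sum of the independent variables $a_j\xi$ by $o(\eta)$, with probability tending to one. By Donsker's theorem, that sum, at time $t/\eta$ and divided by $\eta$, converges to $\kappa$ times Brownian motion, where $\kappa=\lim\sigma\eta^{-3/2}\in[0,1]$. Hence, with probability at least $c$,
$$|\Xi(t)-t\sigma^{4/3}|\le\eta$$
until time $\Lambda/\eta$ or until $|Y_i|\ge r/s$, whichever comes first. This includes the case $\kappa=0$, since the rescaled slope is $\kappa^{4/3}$. On this event the predicted position does stay bounded.

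Put $\tilde Y_i=Y_i-\Xi(i)+i\sigma^{4/3}$. On the event above, $|\tilde Y_i-Y_i|\le\eta$ and
$$\tilde Y_{i+1}-\tilde Y_i=G(Y_i)-Y_i+\sigma^{4/3}\ge c\big(\eta^2+(\tilde Y_i-x_*)^2\big).$$
If $\Lambda$ is large, it follows that $|Y_i|\ge r/s$ for some $i\le\Lambda/\eta\le CN$. At the first such $i$,
$$r/s\le Y_i\le G(r/s)+3\eta .$$
So $Y_i-x_*\asymp1/i_0$, and $X_{ip}$ is an exit point. This proves (7.4).

### 7.5. Starting anywhere

Let $x\in\mathbb I$ and $z=f(x)$, with $X_0=z+\epsilon\xi_0$ again. Let $n$ be least such that
$$z_n\in V\qquad\text{or}\qquad e_n(z)>\theta d_{n+1}(z).$$
Then $e_{n-1}\le\theta d_n$. By Proposition 6.2(b), $n$ is finite and $n\le CT$.

Suppose $e_n\le\theta d_{n+1}$. Then $z_n\in V$ and $e_n|Df^n(z)|\le|z_n|$. By Lemma 3.2, $X_n\in V$ with probability at least $c$. So (ii) and (7.4) give $\omega(x)\ge c$.

Suppose instead that $e_n>\theta d_{n+1}$. Every cut before time $n$ occurred outside $B_r$. So $\epsilon^2/\ell_n^2\le4\alpha(r)\le C$, and therefore $e_n\le Cd_n$. Thus $w=\theta^3\min(d_n,e_n)$ defines a cell $W$ of order $n$. For $u\in W$ and $j<n$, Lemma 2.1 gives
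$$0.9\le|u_j|/|z_j|\le1.1.\tag{7.5}$$

In Case G, (7.5) shows that $\tau\ge n$ on all of $W$.

In Case P, we claim that $\tau\ge n$ on one half of $W$. Suppose $f^j(W)$ meets $B_r$ for some $j<n$, and take the least such $j$. There is $a\in W$ with $|a_j|=r$. Let $W'$ be the half of $W$ on which $|u_j|\ge|z_j|\ge r$.

After time $j$, the orbit of $a$ moves outward under $g$, reaches $\partial I$, and never returns to $I$. If $f^{j'}(W)$ meets $B_r$ for some $j\le j'<n$, then $|a_{j'}|<2r$ by (7.5). So $j'=j+ip$ falls within this outward passage, and $f^{j'-j}=g^i$ on $f^j(W)$. Since $|g|$ is increasing, $|u_{j'}|\ge|g^i(r)|\ge r$ for $u\in W'$. This proves the claim.

In both cases, Lemma 7.1(b) and (7.4) give $\omega(x)\ge c$. The constants are independent of $x$. This contradicts $\inf\omega=0$ and proves (7.3).

### 7.6. Conclusion

Stationary measures exist by compactness. They are absolutely continuous because the noise has a density. Any stationary measure $\mu_\epsilon$ satisfies
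$$\mu_\epsilon(Z)=\int\Phi\,d\mu_\epsilon\le\mu(Z)+o(1).$$
The sequence $\epsilon\to0$ and the sets $Z$ were arbitrary. Hence $\mu_\epsilon\to\mu$ in total variation, uniformly over the choice of stationary measure.

Distinct ergodic stationary measures are mutually singular, so two of them cannot both be close to $\mu$. Therefore $\mu_\epsilon$ is unique for small $\epsilon$. ∎
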